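\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\def\eop{{ \vrule height7pt width7pt depth0pt}\par\bigskip}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Sb}{\overline\Sigma}
\newcommand{\Proof}{\noindent{\bf Proof.} }
\newcommand{\Remark}{\noindent{\bf Remark.} }

\title{Szeg\H{o}--Widom Asymptotics for Extremal Polynomial Growth and Optimal Prediction Measures in $\C^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the exact asymptotics of extremal polynomial growth for a smoothly bounded compact set $K\subset\C^d$, not assumed convex, pseudoconvex or connected, at every point of a nondegenerate extremal curve $\Sigma$. The answer is given by an extremal problem on the normal bundle of $\Sigma$, and the optimal prediction measures concentrate on $\partial\Sigma$. This problem reduces to Widom's when $\Sigma$ is a disc or an annulus, but Widom's formula can fail when $\Sigma$ is triply connected. Without any hypothesis on curves, we show that the Bernstein--Walsh inequality is sharp up to a constant at almost every external point, in the sense of the Monge--Amp\`ere current.
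\end{abstract}

\section{Introduction}

This paper concerns the behaviour in large degree of two extremum problems. Let $\C_n[z]$ be the space of polynomials of degree at most $n$ on $\C^d$, let $K\subset\C^d$ be compact, and let $z_0$ lie outside its polynomial hull $\widehat K$. The first problem is to find the {\it extremal growth}
\[\Phi_n(z_0):=\max\{|p(z_0)|:\ p\in\C_n[z],\ \|p\|_K\le1\}.\]

The second comes from the design of experiments. If a polynomial is observed, with noise, at points distributed according to a probability measure $\mu$ on $K$, then the variance of its least squares prediction at $z_0$ is proportional to
\[K_n^\mu(z_0,z_0):=\sup_{p\in\C_n[z],\ p(z_0)\ne0}\frac{|p(z_0)|^2}{\int_K|p|^2d\mu}.\]
A minimizing measure $\mu_n$ is an {\it optimal prediction measure}. Bos, Levenberg and Ortega-Cerd\`a \cite{BLO} proved that the two problems are equivalent:
\begin{equation}\label{equiv}
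K_n^{\mu_n}(z_0,z_0)=\Phi_n(z_0)^2.
\end{equation}

Let $V$ be the extremal function of $K$, the upper envelope of the plurisubharmonic (psh) functions $u\le\log^+|z|+O(1)$ with $u\le0$ on $K$. Then $\Phi_n^{1/n}\to e^V$, and the Bernstein--Walsh inequality says that
\[m_n(z_0):=\Phi_n(z_0)e^{-nV(z_0)}\le1\]
(see \cite{K}). What remains is to understand $m_n(z_0)$ and $\mu_n$.

For $d=1$ much is known. If $K$ is a finite union of smooth Jordan regions with exterior $\Sigma$, the theory of Widom \cite{W}, written there for $z_0=\infty$, gives
\begin{equation}\label{widom}
m_n(z_0)=M_\Sigma(\chi^n)+o(1).
\end{equation}
Here $\chi$ is the character of $\pi_1(\Sigma)$ given by the periods of the conjugate of $V$, and $M_\Sigma(\alpha)$ is the maximum of $|f(z_0)|$ over multivalued holomorphic functions of character $\alpha$ with $|f|\le1$. For real sets and arcs see \cite{Y,CSZ,BERW}. Charpentier, Levenberg and Wielonsky \cite{CLW} proved that for one smooth Jordan region $\mu_n$ tends to harmonic measure, confirming in that case a conjecture of the authors of \cite{BLO}.

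For $d\ge2$ there are explicit solutions in special cases \cite{BMW}, and bounds for Widom factors of product sets \cite{ABL}. For smooth $K$, standard $L^2$ estimates give $m_n\ge cn^{-A}$. We know of no published analogue of (\ref{widom}).

\medskip
We prove one in Section \ref{SW}. If $z_0$ lies on a nondegenerate extremal curve $\Sigma$, a bordered Riemann surface attached to $K$ along which $V$ is harmonic, then
\[m_n(z_0)=M(\chi^n)+o(1),\]
where $M$ is the value of an extremal problem on the {\it normal bundle} of $\Sigma$. The measures $\mu_n$ concentrate within distance $O(n^{-1/2})$ of the real curve $\partial\Sigma$. In Section \ref{Top} we show that $M=M_\Sigma$ for discs and annuli, and that (\ref{widom}) is false in general. These results assume that the curve exists. In Section \ref{Typ} we drop that assumption and obtain, for every smooth $K$, the exact order $\Phi_n(z_0)\asymp e^{nV(z_0)}$ at almost every point with respect to $(dd^cV)^{d-1}$.

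\section{A Szeg\H{o}--Widom Type Theorem}\label{SW}

Throughout, $d\ge2$ and $K$ is the closure of a bounded open set with $C^2$ boundary. We put $dd^c=\frac i\pi\partial\bar\partial$, $\varrho=\frac12\log(1+|z|^2)$ and $\omega=dd^c\varrho$. Positive constants $c,C$ do not depend on $n$.

The set $K$ is a union of closed balls of some fixed radius $r$, so $V\le{\rm dist}(\cdot,K)/r$. Comparing $V$ with its translates shows that it is Lipschitz. Likewise $V-\varrho$ is the largest $\omega$-psh function on $\PP^d$ that is at most $-\varrho$ on $K$, and comparison with its unitary rotations shows that it is continuous on $\PP^d$.

We identify $\C_n[z]$ with the sections of ${\cal O}(n)$ over $\PP^d$. A local frame of ${\cal O}(1)$ is then a zero-free meromorphic function $E$ whose polar divisor is the hyperplane at infinity. We call $v$ a $C^2$ (psh, harmonic) {\it weight} if $v-\log|E|$ has that property for all local frames.

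H\"ormander's theorem will be used in the following form \cite{D}. On a Stein manifold with K\"ahler form $\beta$, if the curvature of $e^{-2\varphi}$ plus the Ricci form is at least $\epsilon\beta$, then for $\bar\partial$-closed $(0,1)$-forms $g$ one can solve $\bar\partial u=g$ with $\int|u|^2e^{-2\varphi}\le C\epsilon^{-1}\int|g|^2e^{-2\varphi}$.

\subsection{Extremal curves}

Let $\Sigma'\subset\PP^d$ be a smooth, locally closed complex curve. Let $\Sigma\Subset\Sigma'$ be a domain, disjoint from $K$, whose boundary $\Gamma\neq\emptyset$ consists of finitely many disjoint Jordan curves along which $\Sigma'$ crosses $\partial K$ transversally. We write $\delta$ for the distance to $\Sb$ in $\PP^d$, and we shrink $\Sigma'$ around $\Sb$ whenever convenient.

\begin{Definition}\label{nd}
We call $\Sigma$ a nondegenerate extremal curve if near $\Sb$ there is a $C^2$ psh weight $v$, harmonic on $\Sigma'$ and zero on $\Gamma$, such that $V\ge v+c\,\delta^2$.
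\end{Definition}

By the maximum principle $V=v$ on $\Sigma$. Since $v<0$ on $\Sigma'\setminus\Sb$, we have $v>0$ on $\Sigma$, and Hopf's lemma shows that $\Gamma$ is real analytic. Here are two sources of such curves.

\medskip
\noindent{\bf Leaves without holonomy.} Suppose that near $\Sb$ we have $V=\max(\widetilde V,0)$, where $\widetilde V$ is a smooth psh weight whose Levi form has rank $d-1$, and $d\widetilde V|_{\Sigma'}\ne0$ on $\Gamma$. Suppose that $\Sigma'$ is a leaf of the Monge--Amp\`ere foliation of $\widetilde V$ with trivial holonomy, for instance a disc. Then $\Sigma'=\{y=0\}$ for a smooth submersion $y$ that is constant on leaves. Take
\[v=\widetilde V+\epsilon\rho|y|^2,\]
with $\rho<0$ smooth and strictly subharmonic on the leaves. The Levi form of $v$ is at least $c\epsilon|y|^2$ along the leaves and at least $c$ across them, with mixed terms $O(\epsilon|y|)$. So Definition \ref{nd} holds for small $\epsilon$. By Lempert's theory \cite{L}, this covers every point outside a strongly convex body with real analytic boundary.

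\medskip
\noindent{\bf Lemniscates.} Suppose that $K=\{|P|\le1\}$, where $P$ is a polynomial map of degree $k$ that extends to an endomorphism of $\PP^d$. Then $V=\frac1k\log^+|P|$. Let $\xi$ be a unit vector such that $P$ is transversal to the projective line through $0$ and $\xi$, and has no critical value $t\xi$ with $|t|=1$. Each component of $P^{-1}\{t\xi:1<|t|\le\infty\}$ satisfies the definition, with $v=\frac1k\log|\langle P,\xi\rangle|$.

\subsection{The limit problem}

Fix a nondegenerate extremal curve and a point $z_0\in\Sigma\cap\C^d$. We may assume that $\Sigma'$ is $\Sigma$ together with thin collars contained in $K$. By Siu's tubular neighbourhood theorem \cite{S} and the triviality of holomorphic vector bundles on open Riemann surfaces, a neighbourhood of $\Sb$ is biholomorphic to a tube
\[\{(\zeta,w):\ \zeta\in\Sigma',\ w\in\C^{d-1},\ |w|<r_0\},\qquad \Sigma'=\{w=0\},\]
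on which ${\cal O}(1)$ has a frame $E_0$.

Put $b=v-\log|E_0|$. Its Levi form is nonnegative and $b_{\zeta\bar\zeta}=0$ on $w=0$, so $b_{w\bar\zeta}=0$ there. Thus $b_w(\zeta,0)$ is holomorphic. With $b^*$ a harmonic conjugate of $b(\cdot,0)$, set
\[E=E_0\exp\big(b(\zeta,0)+ib^*(\zeta)+2b_w(\zeta,0)\cdot w\big).\]
This is a multivalued frame with single-valued modulus. We let $\chi:\pi_1(\Sigma)\to S^1$ be the character of $1/E$. Taylor's formula gives, uniformly in $\zeta$,
\begin{equation}\label{normal}
v=\log|E|+\Psi(\zeta,w)+o(|w|^2),
\end{equation}
where $\Psi$ is a real quadratic form in $w$ with continuous coefficients. It is psh on $\Sigma'\times\C^{d-1}$, being the limit of $t^{-2}(v-\log|E|)(\zeta,tw)$ as $t\to0$. Any coordinates and frame satisfying (\ref{normal}) will serve below. After shrinking the tube, we have on it, for some $\gamma>0$,
\begin{equation}\label{gap}
V\ge\log|E|+\Psi+2\gamma|w|^2+\gamma\delta^2.
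\end{equation}

Near $\Gamma$ we can parametrize $\partial K$ as $(Z(\zeta,w),w)$, where $\zeta\in\Gamma$, $Z$ is $C^2$ and $Z(\zeta,0)=\zeta$. On $\partial K$ the function $v$ is maximal along $\Gamma$. Hence (\ref{normal}) gives
\begin{equation}\label{q}
-\log|E|=q(\zeta,w)+o(|w|^2)\quad\hbox{on }\partial K,
\end{equation}
with $q$ a real quadratic form in $w$, continuous in $\zeta\in\Gamma$. It records the curvature of $\partial K$ along $\Gamma$. By (\ref{gap}),
\begin{equation}\label{qPsi}
q\ge\Psi+2\gamma|w|^2\quad\hbox{on }\Gamma\times\C^{d-1}.
\end{equation}
We extend the coefficients of $q$ harmonically to $\Sigma$.

\begin{Definition}
For a character $\alpha$ of $\pi_1(\Sigma)$, let ${\cal F}(\alpha)$ be the set of multivalued holomorphic functions $F$ on $\Sigma\times\C^{d-1}$ of character $\alpha$ with $|F|\le e^q$. We set
\[M(\alpha):=\max_{F\in{\cal F}(\alpha)}|F(z_0,0)|.\]
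\end{Definition}

The maximum is attained, by Montel's theorem. The difficulty is that an extremal $F$ need not continue past $\Gamma$, and may be much larger than $e^\Psi$, so we cannot simply cut it off and correct it to a polynomial. This can be done for the class ${\cal R}$ of functions $R$ that are holomorphic on $\Sigma''\times\C^{d-1}$ for some neighbourhood $\Sigma''$ of $\Sb$ in $\Sigma'$, and satisfy
\[|R|\le Ce^{\Psi+\epsilon|w|^2}\quad\hbox{for some }\epsilon<2\gamma.\]
This class is closed under $\partial/\partial w_j$, under multiplication by $w_j$, and under multiplication by functions of $\zeta$ holomorphic near $\Sb$.

\begin{Lemma}\label{G}
There is $G\in{\cal R}$ with $G(\zeta,0)\equiv1$ and $|G|\le Ce^{\Psi+\gamma|w|^2}$. The function $M$ is positive and continuous.
\end{Lemma}
\Proof Let $\theta(w)$ be a cutoff function equal to $1$ near $0$. On $\Sigma'\times\C^{d-1}$, with a flat metric, solve $\bar\partial u=\bar\partial\theta$ with
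\[\varphi=\Psi+\tfrac\gamma2|w|^2+(d-1)\log|w|+\rho(\zeta),\]
where $\rho$ is bounded and uniformly strictly subharmonic. The logarithmic term forces $u(\zeta,0)=0$. Put $G=\theta-u$. The mean value inequality, on polydiscs of small fixed radius in $\zeta$ and radius $1$ in $w$, gives the bound near $\Sb$.

On an open Riemann surface the periods of a holomorphic $1$-form can be prescribed freely (Behnke--Stein). Exponentiating primitives gives zero-free holomorphic functions $f_\alpha$ on $\Sigma'$ of each character $\alpha$, which locally may be chosen continuously in $\alpha$. By (\ref{qPsi}) and the maximum principle, $cf_\alpha G\in{\cal F}(\alpha)$. Multiplication by $f_{\alpha'}/f_\alpha$, whose modulus is close to $1$ on $\Sb$ for $\alpha'$ near $\alpha$, proves continuity. \eop

\begin{Lemma}\label{real}
Let $R\in{\cal R}$, and let $f_n$ be uniformly bounded holomorphic functions on $\Sigma'$ of character $\chi^n$. Let $\theta$ be a cutoff function, equal to $1$ near $\Sb$ and supported in the part of the tube over $\Sigma''$. Put
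\[s_n=\theta E^nf_n(\zeta)R(\zeta,\sqrt n\,w).\]
Then $|s_n|\le Ce^{nV-n\gamma\delta^2}$, and there are $p_n\in\C_n[z]$ such that $(p_n-s_n)e^{-nV}\to0$ uniformly on $K\cup\{z_0\}$.
\end{Lemma}
\Proof The bound follows from (\ref{gap}). It holds for $|\bar\partial s_n|_\omega$ as well, and $\bar\partial s_n=0$ on a set $\{\delta<2\delta_0\}$. Since $\omega$ has positive Ricci curvature, we can solve $\bar\partial u_n=\bar\partial s_n$ on $\C^d$ with
\[\int|u_n|^2e^{-2nV}\omega^d\le Ce^{-cn}.\]
The entire function $p_n=s_n-u_n$ has finite norm, so it lies in $\C_n[z]$.

Let $y\in K\cup\{z_0\}$. On the ball of radius $1/n$ about $y$ the oscillation of $nV$ is bounded. If $\delta(y)\le\delta_0$, then $u_n$ is holomorphic on this ball, and the mean value inequality shows that $u_n(y)e^{-nV(y)}$ is exponentially small. Otherwise $s_ne^{-nV}$ is exponentially small on the ball, and we apply the mean value inequality to $p_n$ instead. \eop

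\subsection{The asymptotics}

We need the F.~and M.~Riesz theorem for bordered surfaces \cite{R}: if a complex measure $\sigma$ on $\Gamma$ satisfies $\int h\,d\sigma=a\,h(z_0)$ for all $h$ holomorphic near $\Sb$, then $\sigma$ is absolutely continuous with respect to arc length, and the identity holds for all $h\in H^\infty(\Sigma)$.

\begin{Theorem}\label{main}
Let $z_0\in\C^d$ lie on a nondegenerate extremal curve $\Sigma$. Then
\[\Phi_n(z_0)=e^{nV(z_0)}\big(M(\chi^n)+o(1)\big).\]
Moreover, let $P_n$ be polynomials of extremal growth and $\mu_n$ optimal prediction measures for $z_0$.
\begin{enumerate}
\item[(a)] Along any sequence with $\chi^n\to\alpha$, the functions $(P_n/E^n)(\zeta,w/\sqrt n)$ form a normal family on $\Sigma\times\C^{d-1}$, and every limit is extremal for $M(\alpha)$.
\item[(b)] We have $\displaystyle\lim_{A\to\infty}\liminf_{n\to\infty}\mu_n\{z:{\rm dist}(z,\Gamma)\le A/\sqrt n\}=1$.
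\item[(c)] Every weak-$*$ limit $\mu$ of the $\mu_n$ is absolutely continuous with respect to arc length on $\Gamma$, and $\int h\,d\mu=h(z_0)$ for all $h\in H^\infty(\Sigma)$.
\end{enumerate}
\end{Theorem}
\Proof By compactness and the continuity of $M$, it suffices to work along a subsequence on which $\chi^n\to\alpha$ and $m_n(z_0)\to m$. We pass to further subsequences as needed.

\medskip
{\it The upper bound.} For small $w'$, the slice $\{\zeta:(\zeta,w')\notin K\}$ is relatively compact in $\Sigma'$, and its boundary tends to $\Gamma$ as $w'\to0$. Put $F_n(\zeta,w)=(P_n/E^n)(\zeta,w/\sqrt n)$. By (\ref{q}), on the boundary of the slice for $w'=w/\sqrt n$ we have $\log|F_n|\le q+o(1)$, uniformly for bounded $w$. Approximate the coefficients of $q$ uniformly on $\Sb$ by functions harmonic near $\Sb$, and apply the maximum principle. This gives $\limsup\log|F_n|\le q$ locally uniformly on $\Sigma\times\C^{d-1}$. So the $F_n$ form a normal family, and each limit $F$ lies in ${\cal F}(\alpha)$ and has $|F(z_0,0)|=m$. In particular $m\le M(\alpha)$.

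\medskip
{\it The limit of the measures.} Normalize $P_n(z_0)>0$. By (\ref{equiv}),
\[|p(z_0)|\le\Phi_n(z_0)\|p\|_{L^2(\mu_n)},\qquad p\in\C_n[z].\]
Taking $p=P_n$ shows that $|P_n|=1$ on the support of $\mu_n$, which therefore lies in $\partial K$ for large $n$. It also shows that equality holds for $P_n$, whence
\begin{equation}\label{rep}
e^{-nV(z_0)}p(z_0)=m_n(z_0)\int p\,\overline{P_n}\,d\mu_n,\qquad p\in\C_n[z].
\end{equation}

Let $f=f_\alpha$. Choose $f_n$ of character $\chi^n$ with $|f_n|\to|f|$ uniformly and $(E^nf_n)(z_0)>0$. Restrict the measures $\mu_n$ and $E^nf_n\overline{P_n}\,\mu_n$ to the tube, and push them forward by $(\zeta,w)\mapsto(\zeta,\sqrt n\,w)$. By (\ref{q}) we may assume that the images converge vaguely to measures $\widetilde\mu$ and $\nu$ on $\Gamma\times\C^{d-1}$, with
\begin{equation}\label{dom}
\|\widetilde\mu\|\le1,\qquad|\nu|\le|f|e^{-q}\,\widetilde\mu.
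\end{equation}
Apply (\ref{rep}) to the polynomials of Lemma \ref{real}. On the part of $K$ where $|w|\ge A/\sqrt n$ we have $|s_n|\le Ce^{-cA^2}$, so we may pass to the limit:
\[m\int R\,d\nu=|f(z_0)|\,R(z_0,0),\qquad R\in{\cal R}.\]
Taking $R=G$ shows that $m>0$.

Let $N\subset\Gamma$ be a set of zero length carrying the singular part of the projection of $\widetilde\mu$ to $\Gamma$. Let $\widetilde\mu_a$ and $\nu_a$ be the restrictions of our measures to $\{\zeta\notin N\}$. We may replace $R$ by $hR$ for any $h$ holomorphic near $\Sb$, so the F.~and M.~Riesz theorem applies to the projection of $R\nu$. It yields
\begin{equation}\label{rep2}
m\int h(\zeta)R\,d\nu_a=|f(z_0)|\,h(z_0)R(z_0,0),\qquad h\in H^\infty(\Sigma),\ R\in{\cal R}.
\end{equation}

\medskip
{\it From ${\cal R}$ to ${\cal F}(\alpha)$.} Let $F\in{\cal F}(\alpha)$. The quotient $F^\flat=F/f$ is single-valued, and its Taylor coefficients in $w$ lie in $H^\infty(\Sigma)$. By Cauchy's estimates, for almost every $\zeta\in\Gamma$ their boundary values define an entire function of $w$, again with $|fF^\flat|\le e^q$. Consider
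\[I(s)=\int F^\flat(\zeta,sw)\,G\big(\zeta,\sqrt{1-s^2}\,w\big)\,d\nu_a.\]
By (\ref{dom}), the integrand is dominated with respect to $\widetilde\mu$ by a constant times the exponential of
\[q(\zeta,sw)+\Psi\big(\zeta,\sqrt{1-s^2}\,w\big)+\gamma|1-s^2|\,|w|^2-q(\zeta,w).\]
For $0\le s\le1$ this quadratic form is at most $-\gamma(1-s^2)|w|^2$, by (\ref{qPsi}). It therefore remains negative definite for complex $s$ near $[0,1)$. Hence $I$ is holomorphic near $[0,1)$ and continuous on $[0,1]$.

Each $s$-derivative of the integrand at $s=0$ is a finite sum of terms $h(\zeta)R$, where $h\in H^\infty(\Sigma)$ and $R\in{\cal R}$ is a monomial in $w$ times a $w$-derivative of $G$. The $s$-derivatives of positive order vanish on $w=0$. By (\ref{rep2}), all derivatives of $I$ vanish at $0$, and so
\[m\,I(1)=m\,I(0)=|f(z_0)|\,F^\flat(z_0,0).\]
As $G(\zeta,0)=1$, it follows that
\[|F(z_0,0)|\le m\int|F|e^{-q}\,d\widetilde\mu_a,\qquad F\in{\cal F}(\alpha).\]

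\medskip
{\it Conclusion.} Apply this to $hF$, where $F$ is extremal and $|h|\le1$. By homogeneity,
\begin{equation}\label{last}
M(\alpha)\,|h(z_0)|\le m\int|h|\,d\widetilde\mu_a,\qquad h\in H^\infty(\Sigma).
\end{equation}
With $h=1$ we obtain $M(\alpha)\le m\|\widetilde\mu_a\|\le m\le M(\alpha)$. Thus $m=M(\alpha)$, which proves the asymptotic formula and (a).

We also obtain $\|\widetilde\mu_a\|=1$. So no mass was lost in the vague limit, which is (b), and $\mu$ is the projection of $\widetilde\mu_a$, which is absolutely continuous. Finally, (\ref{last}) gives $|1+th(z_0)|\le\int|1+th|\,d\mu$ for all complex $t$. The first order terms at $t=0$ give (c). \eop

\section{When Does Widom's Formula Hold?}\label{Top}

Restriction to $w=0$ shows that $M\le M_\Sigma$. Whether equality holds is decided by a problem of second order.

\begin{Lemma}\label{gauss}
The following are equivalent:
\begin{enumerate}
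\item[(i)] $M=M_\Sigma$;
\item[(ii)] $M(\alpha)=1$ for some $\alpha$;
\item[(iii)] there is a complex quadratic form $S(\zeta,w)$ in $w$, with coefficients in $H^\infty(\Sigma)$, such that $\re S\le q$.
\end{enumerate}
\end{Lemma}
\Proof Since $M_\Sigma(1)=1$, (i) implies (ii). Given (iii), the functions $f(\zeta)e^S$ show that (i) holds.

Assume (ii), and let $F$ be extremal. By the maximum principle we may take $F(\zeta,0)\equiv1$. Expand $\log F$ in powers of $w$. The inequality $\log|F|\le q$ forces the linear term to vanish and the quadratic term $S$ to satisfy $\re S\le q$. Replacing $w$ by $e^{it}w$ shows that the coefficients of $S$ are bounded. \eop

\subsection{The disc and the annulus}

We use two classical facts about bounded matrix functions on the unit circle \cite{P}. If $A\ge cI$, then $A=O^*O$ with $O,O^{-1}\in H^\infty$. By the Nehari--Page theorem, the distance from $B$ to $H^\infty$ is attained, and equals the norm of the bilinear form $\int t\,y^TBx$ on vector-valued $H^2$. These integrals are with respect to normalized arc length.

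\begin{Theorem}\label{disc}
If the nondegenerate extremal curve $\Sigma$ is a disc or an annulus, then Widom's formula (\ref{widom}) holds. If it is a disc, then $\Phi_n(z_0)\sim e^{nV(z_0)}$, and every sequence of optimal prediction measures converges weak-$*$ to the harmonic measure of $z_0$ in $\Sigma$.
\end{Theorem}
\Proof Let $\pi:\D\to\Sigma$ be the universal covering. Its radial limits lie in $\Gamma$ almost everywhere. For $|t|=1$ write
\[q(\pi(t),w)=w^*A(t)w+\re\,w^TB(t)w,\]
with $A$ Hermitian and $B$ symmetric. The means of $\Psi$ over circles $\{e^{i\tau}w\}$ are nonnegative, so (\ref{qPsi}) gives $A\ge2\gamma I$. Factor $A=O^*O$, and put $B'=(O^{-1})^TBO^{-1}$.

For a vector polynomial $x$, the function
\[t\mapsto\Psi\big(\pi(t^2),\ t\,O(t^2)^{-1}x(t^2)\big)\]
is bounded and subharmonic on $\D$, and vanishes at $0$. Since $\Psi\le q$ over $\Gamma$,
\[0\le\int|x|^2+\re\int t\,x^TB'x.\]
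Multiplying $x$ by unimodular constants gives $|\int t\,x^TB'x|\le\|x\|^2$. By polarization, the symmetric form $\int t\,y^TB'x$ has norm at most $1$. Hence $\|B'-S'\|_\infty\le1$ for some $S'\in H^\infty$. The quadratic form $S(t,w)=(Ow)^TS'Ow$ then satisfies
\[\re S(t,w)\le q(\pi(t),w)\]
almost everywhere on the circle, and so on $\D$, as both sides are bounded and harmonic in $t$.

The holomorphic quadratic forms satisfying this inequality make up a convex set that is compact for locally uniform convergence and invariant under the deck group. That group is trivial or infinite cyclic, so a limit of Ces\`aro means of the translates of $S$ is invariant. This is condition (iii) of Lemma \ref{gauss}.

For a disc $\chi=1$, and harmonic measure is the only probability measure satisfying Theorem \ref{main}(c). \eop

\subsection{Three boundary curves}

The topology of $\Sigma$ entered only in the final averaging. It is known that such holomorphic averaging can fail on multiply connected domains (Barrett \cite{Ba}; see McMullen \cite{McM} for the role of amenability). We now show that extremal polynomials detect this failure.

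\begin{Theorem}\label{pants}
There are a smoothly bounded compact set $K\subset\C^2$ and a triply connected nondegenerate extremal curve $\Sigma$, with $\chi^3=1$, such that
\[\limsup_{n\to\infty}\Phi_n(z_0)e^{-nV(z_0)}<1\]
for every $z_0\in\Sigma\cap\C^2$. In particular (\ref{widom}) fails.
\end{Theorem}
\Proof Let $(x,y)$ be the coordinates of $\C^2$. For $0<\epsilon<1$ put
\[E=\Big(\frac{x^3-1}{\epsilon}\Big)^{1/3},\qquad\zeta=\frac1{x-1},\qquad w=\frac y{x-1}.\]
Then $(\zeta,w)$ is an affine chart of $\PP^2$, and $E$ is a multivalued frame over $X\times\C$, where $X=\{\zeta\in\C:3\zeta^2+3\zeta+1\ne0\}$. Let $\Sigma\Subset X$ be the part of the line $w=0$ where $1<|E|\le\infty$.

Let $\lambda|d\zeta|$ be the Poincar\'e metric of $X$, so that $\lambda=|t'|/(1-|t|^2)$ for every local inverse $t$ of a universal covering $\D\to X$. Put
\[B=\partial_\zeta\log\lambda,\qquad\Psi=\lambda|w|^2+\re(Bw^2),\qquad q=\Psi+\lambda|w|^2.\]
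(This formula for $q$ will be that of (\ref{q}) over $\Gamma$.) As the covering varies, the number
\[\frac{t''}{2t'}=B-\frac{t'\,\bar t}{1-|t|^2}\]
runs over the open disc with centre $B$ and radius $\lambda$. So $\Psi$ is locally the supremum of the pluriharmonic functions $\re(t''w^2/2t')$, and is psh. Since $\log\lambda$ is subharmonic, $q$ is psh as well.

Put $u=\log|E|+q$, and consider the tube $\{\log|E|>-2,\ |w|<r_0\}$. If $r_0$ is small and then $A$ is large, the function $u_0=\max(\log|Ay|,-1)$ exceeds $u$ near the boundary of the tube. Hence $\max(u,u_0)$, extended by $u_0$, is psh on $\C^2$ and of logarithmic growth. It equals $u$ on a neighbourhood of $\Sb$. Let $K$ be any smoothly bounded compact subset of $\{u\le0\}$ that lies in this neighbourhood and coincides with $\{u\le0\}$ near $\Gamma$. Then $V\ge\max(u,0)$ near $\Sb$. For $v=\log|E|+\Psi$ we get
\[V-v\ge\max\big(\lambda|w|^2,\ -\log|E|-\Psi\big)\ge c\,\delta^2.\]
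So $\Sigma$ is nondegenerate extremal, (\ref{normal}) and (\ref{q}) hold, and $\chi^3=1$.

Suppose that Lemma \ref{gauss}(iii) holds, with $S=\sigma(\zeta)w^2$. Then $|B-\sigma|\le2\lambda$ almost everywhere on $\Gamma$. We have $\partial_{\bar\zeta}B=\lambda^2$, so the theorems of Stokes and Cauchy give
\[2\int_\Sigma\lambda^2\,dA=\Big|\int_\Gamma(B-\sigma)\,d\zeta\Big|\le2\int_\Gamma\lambda\,|d\zeta|.\]
As $\epsilon\to0$ the left side increases, while the right side tends to $0$ because the three curves of $\Gamma$ recede into the cusps of $X$. Thus (iii) fails for small $\epsilon$. Then $M(\alpha)<1$ for every $\alpha$, and Theorem \ref{main} applies. \eop

\section{A Typical Point External to a Smooth Set}\label{Typ}

We now assume nothing about extremal curves or about the regularity of $V$. The plan is to extend peak functions from a hypersurface, and then to pass from $L^2$ bounds to uniform bounds by summing products of orthonormal polynomials.

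Fix a large $n$ and put $L=\{V\le2/n\}$. Let $K_j(z)$ be the Bergman function of $\C_j[z]$ for Lebesgue measure on $L$, and let $Q_j=K_j-K_{j-1}$, with $K_{-1}=0$. Thus $Q_j$ is the sum of the squared moduli of the orthonormal polynomials of degree exactly $j$.

\begin{Lemma}\label{square}
We have $\sum_{j=0}^nQ_je^{-2jV}\le Cn^{d+1}$ on $\C^d$.
\end{Lemma}
\Proof Let $x\in\overline{B(a,r)}\subset K$, so that $V\le\log^+(|z-a|/r)$. The complex ellipsoid centred at $x$, with radius $r/n$ in the direction $x-a$ and radii $r/\sqrt n$ in the orthogonal directions, lies in $L$. The mean value inequality gives $K_n\le Cn^{d+1}$ on $K$.

For a probability vector $(\pi_j)$, the function $\sum\pi_j\log(Q_j/\pi_j)$ is psh. It is at most $\log K_n$, by concavity, and at most $2(\sum j\pi_j)\log^+|z|+O(1)$. By the definition of $V$,
\[\sum_j\pi_j\log\big(Q_je^{-2jV}/\pi_j\big)\le\log(Cn^{d+1})\quad\hbox{on }\C^d.\]
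At a given point, choose $\pi_j$ proportional to $Q_je^{-2jV}$. \eop

Let $H=\{h=0\}$ be an algebraic hypersurface of degree $\ell$ that misses $\widehat K$ and has smooth closure $\overline H\subset\PP^d$. For $x\in H$ put
\[B_j(x)=\sup_{p\in\C_j[z],\ p(x)\neq0}\frac{|p(x)|^2e^{-2jV(x)}}{\int_H|p|^2e^{-2jV}\omega^{d-1}},\qquad\tau_H=(dd^cV|_H)^{d-1}.\]
We use three known theorems.
\begin{enumerate}
\item[(A)] (Ohsawa--Takegoshi--Manivel \cite{D2}.) If $\varphi-2\ell\varrho$ is psh on $\C^d$, then every holomorphic $f$ on $H$ has an entire extension $F$ with
\[\int|F|^2e^{-2\varphi}\omega^d\le C_H\int_H|f|^2e^{-2\varphi}\omega^{d-1}.\]
Also, if $\varphi$ is psh on a ball with centre $x$, there is a holomorphic $f$ with $f(x)=e^{\varphi(x)}$ such that the mean of $|f|^2e^{-2\varphi}$ is at most a dimensional constant.
\item[(B)] (Berndtsson \cite[Theorem 1.1]{Be}.) If $\varphi_s(z)$ is psh in $(s,z)\in\C\times\C^d$, then the logarithm of the Bergman function for $e^{-2\varphi_s}$ is subharmonic in $s$.
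\item[(C)] (Berman--Boucksom--Witt Nystr\"om \cite[Theorem B]{BBW}, applied to the continuous psh weight $V$ on $\overline H$.) The measures $j^{1-d}B_j\,\omega^{d-1}$ converge weak-$*$ to $\tau_H/(d-1)!$.
\end{enumerate}
The use of (B) in the next proof is adapted from Berndtsson and Lempert \cite{BL}.

\begin{Lemma}\label{gain}
For $x\in H$ and $n/4\le j\le n$ we have $K_j(x)e^{-2jV(x)}\ge c\,nB_j(x)$, with $c$ independent of $x$.
\end{Lemma}
\Proof Put $U=\max(V-2/n,0)$. Scale $h$ so that $\|h\|_K\le e^{-2\ell}$, which gives $\log|h|\le\ell U$. Choose $t,b>0$ with $|h|\ge e^{-b}$ on $\{V\le3t\}$, and put $a=\ell+b/t$. Define
\[g+aU=\begin{cases}\log|h|+(a-\ell)U&\hbox{where }U\ge t,\\ \max\big(\log|h|+(a-\ell)U,\,0\big)&\hbox{where }U\le2t.\end{cases}\]
The two formulas agree on the overlap when $n\ge2/t$. So $g+aU$ is psh, $g\le0$, $g=0$ on $L$, and $g\le\log|z-x|+O(1)$ near $x$.

Let $\varphi=(j-2\ell)U+2\ell\varrho$, so that $|\varphi-jV|\le C$. With $k=(j-2\ell)/a$, the function
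\[\varphi_s=\varphi+k\max(g+\re s,0)\]
is psh in $(s,z)$. The entire functions in $L^2(e^{-2\varphi_s}\omega^d)$ are those of $\C_j[z]$. Let $\kappa(s)$ be the Bergman function of this space at $x$. By (B), $\log\kappa$ is convex for real $s$. On a ball of radius comparable to $e^{-s}$ about $x$ we have $\varphi_s=\varphi$, so $\kappa(s)=O(e^{2ds})$ as $s\to+\infty$. Therefore $\kappa(s)\le e^{2ds}\kappa(0)$ for $s\ge0$.

Let $F$ have minimal norm for $s=0$, subject to $F(x)=1$. For $s>0$ we have $\varphi_s\ge\varphi$ everywhere and $\varphi_s=\varphi+ks$ on $L$. Hence
\[\frac{e^{-2ds}}{\kappa(0)}\le\int|F|^2e^{-2\varphi_s}\omega^d\le\frac1{\kappa(0)}-(1-e^{-2ks})\int_L|F|^2e^{-2\varphi}\omega^d.\]
Letting $s\to0$ gives $\int_L|F|^2e^{-2\varphi}\omega^d\le d/(k\kappa(0))$, so that $K_j(x)\ge c\,n\kappa(0)$. Finally, $\kappa(0)\ge c\,e^{2jV(x)}B_j(x)$ by (A). \eop

\begin{Lemma}\label{contact}
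The measure $\tau_H$ is absolutely continuous on $H$, and $\liminf_jj^{1-d}B_j(x)>0$ for $\tau_H$-almost every $x$.
\end{Lemma}
\Proof Since $V\ge c$ on $H$, Lemma \ref{square} gives $\sum_{j\le n}K_je^{-2jV}\le Cn^{d+1}$ there. By Lemma \ref{gain}, the average of $j^{1-d}B_j$ over $n/4\le j\le n$ is uniformly bounded. So (C) gives $\tau_H\le C\omega^{d-1}$.

For $0<\eta<1$, let $\psi$ be the largest $(1-\eta)\omega$-psh function on $\overline H$ lying below the continuous function $V-\varrho$. The measure $((1-\eta)\omega+dd^c\psi)^{d-1}$ has mass $(1-\eta)^{d-1}\ell$ and is carried by the contact set $\{\psi=V-\varrho\}$. If $u\le u'$ are bounded psh functions, then on $\{u=u'\}$ the Monge--Amp\`ere measure of $u$ is at most that of $u'$. (For these facts see \cite{GZ}.) So the contact set has $\tau_H$-measure at least $(1-\eta)^{d-1}\ell$, out of a total mass $\ell$. Let $\eta\to0$. For $\tau_H$-almost every $x$ we obtain $\eta>0$ and a function $v=\psi+\varrho$ on $H$ with
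\[v\le V,\qquad v(x)=V(x),\qquad dd^cv\ge\eta\omega.\]

Take coordinates $\xi$ on $H$ centred at such a point. By (A) there is a holomorphic $f$ on the ball $|\xi|<A/\sqrt j$ with $f(x)=e^{jV(x)}$ and $\int|f|^2e^{-2jv}\le C_Aj^{1-d}$. Let $\theta$ be a fixed cutoff function, equal to $1$ near the centre, rescaled to this ball. Put
\[\Lambda=(d-1)\,\theta\log(\sqrt j\,|\xi|/A)\le0.\]
Then $dd^c\Lambda\ge-CjA^{-2}\omega$, so $dd^c(jv+\Lambda)\ge j\eta\omega/2$ for a large fixed $A$. We have $|\bar\partial\theta|^2\le Cj$, and $\Lambda$ is bounded where $\bar\partial\theta\ne0$. For large $j$ we can therefore solve $\bar\partial u=f\bar\partial\theta$ on $H$ with
\[\int_H|u|^2e^{-2jv-2\Lambda}\omega^{d-1}\le Cj^{1-d}.\]
This forces $u(x)=0$. Thus $p=\theta f-u$ has $p(x)=e^{jV(x)}$ and $\int_H|p|^2e^{-2jV}\omega^{d-1}\le Cj^{1-d}$. It extends to a section of ${\cal O}(j)$ over $\overline H$, and every such section is the restriction of an element of $\C_j[z]$. \eop

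\begin{Theorem}\label{ae}
Let $K\subset\C^d$ be the closure of any bounded open set with $C^2$ boundary. On $\C^d\setminus\widehat K$ the measure $\tau=(dd^cV)^{d-1}\wedge\omega$ is nonzero and absolutely continuous. For $\tau$-almost every $z_0$ there is $c(z_0)>0$ such that
\[c(z_0)\,e^{nV(z_0)}\le\Phi_n(z_0)\le e^{nV(z_0)}\quad\hbox{for all }n.\]
\end{Theorem}
\Proof We first prove the inequality at a point $x\in H$ given by Lemma \ref{contact}. It is enough to consider large $n$. Put $a_i=n^{-d}Q_i(x)e^{-2iV(x)}$. The three lemmas give, for some $c_1>0$,
\[\sum_{i\le n}a_i\le Cn,\qquad\sum_{i\le j}a_ie^{-2(j-i)V(x)}\ge c_1\quad(n/4\le j\le n).\]
By the first inequality there is $J$, independent of $n$, such that
\[\sum_{j\le n}\ \sum_{i<j-J}a_ie^{-2(j-i)V(x)}\le c_1n/40.\]
So for all but at most $n/20$ values of $j\in[n/4,n]$ there is an index $i(j)\in[j-J,j]$ with $a_{i(j)}\ge c_1/(2J+2)$. Let ${\cal J}$ be the set of $j\in[n/4,3n/4]$ for which both $i(j)$ and $i(n-j)$ are defined. It has at least $n/4$ elements.

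Let $F_i$ be the unit vector of $\C_i[z]\ominus\C_{i-1}[z]$ in $L^2(L)$ with $F_i(x)=\sqrt{Q_i(x)}$, and put
\[p=\sum_{j\in{\cal J}}F_{i(j)}F_{i(n-j)}\in\C_n[z].\]
The map $j\mapsto i(j)$ is at most $(J+1)$-to-one. By the Cauchy--Schwarz inequality, on $K$ we have
\[|p|\le(J+1)\sum_{i\le n}|F_i|^2\le(J+1)K_n\le Cn^{d+1}.\]
At $x$ every term is positive and at least $c\,n^de^{(n-2J)V(x)}$. Hence $p(x)\ge c\,n^{d+1}e^{nV(x)}$, as required.

Now let $z\notin\widehat K$, and take a polynomial $h$ with $|h(z)|>\|h\|_K$. Generic small perturbations $h_1,\dots,h_d$ of $h$ are local coordinates at $z$, and their level sets through points near $z$ miss $\widehat K$ and have smooth closures. Near $z$ the measure $\tau$ is comparable to the sum over $k$ of the measures
\[(dd^cV)^{d-1}\wedge\tfrac i2\,dh_k\wedge d\overline{h_k}=\int\tau_{\{h_k=t\}}\,dA(t).\]
This slicing formula is Fubini's theorem when $V$ is smooth, and it passes to uniform limits of psh functions. It shows that $\tau$ is absolutely continuous and gives no mass to the Borel set $\{\inf_nm_n=0\}$. Since each $\tau_H$ has mass $\ell$, it also shows that $\tau\ne0$. \eop

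\Remark By (\ref{equiv}), at these points the minimal prediction variance is of exact order $e^{2nV(z_0)}$. \eop

The measure $\tau$ cannot be replaced by Lebesgue measure.

\begin{Proposition}\label{bad}
There is a polynomially convex, star-shaped set $K\subset\C^2$ with $C^\infty$ boundary such that $\liminf_nm_n=0$ on a nonempty open subset of $\C^2\setminus K$.
\end{Proposition}
\Proof Take disjoint closed discs $\Delta_j\subset\{2<|\zeta|<3\}$ that shrink to a point outside all of them. Take Jordan domains $\Omega_j\subset\{|\zeta|<4\}$ that contain $\overline\D\cup\Delta_j$ and miss the other discs. Choose a finite set $A_j$ in the interior of $\Delta_j$ whose Blaschke product $b_j$ for $\Omega_j$ satisfies $|b_j|\le j^{-2}$ on $\overline\D$.

There is $s_j>0$ such that, for $f$ holomorphic on $\Omega_j$ and $\frac14\le\beta\le\frac12$,
\begin{equation}\label{imp}
|f|\le\prod_{a\in A_j}\max(|\zeta-a|,s_j)^\beta\ \hbox{ on }\Omega_j\quad\Longrightarrow\quad|f|\le\frac2j\prod_{a\in A_j}|\zeta-a|^\beta\ \hbox{ on }\overline\D.
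\end{equation}
Indeed, for $s_j=0$ the function $f$ vanishes on $A_j$, and Schwarz's lemma improves its bound by the factor $|b_j|^{1-\beta}\le1/j$. A normal families argument then gives (\ref{imp}) for small $s_j$.

Let $\nu_j$ be a sum of smooth radial bumps in $\Delta_j$, one centred at each point of $A_j$, of radius at most $s_j$ and mass $1/(2n_j)$. If the integers $n_j$ grow fast enough, then $\sum\nu_j$ is smooth and has mass less than $1$. Add a bump in $\{|\zeta|>4\}$ to obtain a probability measure $\nu$. Put
\[u(z)=\int\log|z_2-az_1|\,d\nu(a),\qquad K=\{u\le0\}.\]
The function $u$ is psh, logarithmically homogeneous and smooth off the origin. So $K$ has the stated properties, and $V=\max(u,0)$.

If $\|p\|_K\le1$, then each homogeneous part $p_k$ satisfies $|p_k|\le e^{ku}$. On $\Omega_j$, the function $u(1,\zeta)$ is the potential of $\nu_j$ plus a harmonic function. For $n_j/2\le k\le n_j$ we apply (\ref{imp}) with $\beta=k/(2n_j)$, and find that $|p_k|\le(2/j)e^{ku}$ where $|z_2|<|z_1|$. Summing over $k$, at such points outside $K$ we get
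\[m_{n_j}\le\frac{2/j+e^{-n_jV/2}}{1-e^{-V}}\longrightarrow0.\]
\noindent\eop

It is natural to ask whether exact asymptotics hold at almost all the points of Theorem \ref{ae}. We have not proved this. It would presumably require a version of Theorem \ref{main} for Monge--Amp\`ere leaves that are not compact. Sets $K\subset{\mathbb R}^d$ also lie outside the scope of our results.

\end{document}
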